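\documentclass[english]{smfart}
\usepackage[english]{babel}
\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\PP}{{\mathcal{P}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\VV}{{\mathcal{V}}}
\newcommand{\XX}{{\mathcal{X}}}
\newcommand{\odd}{{\mathrm{odd}}}
\newcommand{\ord}{{\mathrm{ord}}}
\newcommand{\Sel}{{\mathrm{Sel}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\ip}[1]{\langle #1 \rangle}

\title[equidistribution of class numbers]{$2$-adic equidistribution of class numbers of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter
\maketitle
\tableofcontents

\section{Introduction}

The behavior of class numbers at the prime $2$ has been studied since Gauss. Let $-D$ be the discriminant of an imaginary quadratic field, let $h(D)$ be its class number, and let $t(D)$ be the number of primes dividing $D$. The ideal classes fall into $2^{t(D)-1}$ genera, each of which contains
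$$H(D)=h(D)/2^{t(D)-1}$$
classes. We will determine how the integer $H(D)$ is distributed in $\Z_2$. Throughout, fields are ordered by $D$ and densities are natural densities.

The valuation of $H(D)$ is well understood. R\'edei expressed the $4$-rank of the class group through a matrix of Legendre symbols, and its distribution was found by Gerth \cite{gerth} and Fouvry--Kl\"uners \cite{fk}. In \cite{smith}, Smith proved that $2\,\mathrm{Cl}(-D)[2^\infty]$ is isomorphic to a given finite abelian $2$-group $B$ with density $|\mathrm{Aut}(B)|^{-1}\prod_{i\geq 1}(1-2^{-i})$. It follows that $\ord_2H(D)=j$ with density
\begin{equation}\label{smithdensity}
2^{-j}\prod_{i>j}(1-2^{-i}).
\end{equation}

The unit part of $H(D)$ is the odd part $h_\odd(D)$ of the class number, and it is of a different nature. Its residue modulo $4$ already depends on the Sylow subgroups of the class group at all primes congruent to $3$ modulo $4$. The question of how this residue behaves is an old one: for a prime $p>3$ with $p\equiv 3\pmod 4$ one has $(\frac{p-1}{2})!\equiv(-1)^{(h(p)+1)/2}\pmod p$, and the problem of determining this sign goes back to Dirichlet (see \cite{mordell}). The heuristics of Cohen and Lenstra \cite{cl}, applied independently at all odd primes, suggest that $h_\odd(D)$ is equidistributed among the odd classes modulo any power of $2$.

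Theorems on the odd part of the class group, such as those of Davenport--Heilbronn \cite{dh} and Kohnen--Ono \cite{ko}, concern one odd prime at a time and do not bear on this prediction. The recent theorem of Kim \cite{kim} on half-integral weight forms modulo powers of $2$ concerns divisibility of coefficients rather than their unit parts. To our knowledge the prediction was open even modulo $4$. We prove it for every power of $2$.

\begin{theo}\label{maintheorem}
Let $k\geq 1$ and let $a$ be odd. The imaginary quadratic fields with $h_\odd(D)\equiv a\pmod{2^k}$ have density $2^{1-k}$. Moreover, for each $j\geq 0$,
\begin{multline*}
\#\{D\leq X\ |\ \ord_2H(D)=j,\ h_\odd(D)\equiv a\ (\mathrm{mod}\ 2^k)\}\\
=2^{1-k}\,\#\{D\leq X\ |\ \ord_2H(D)=j\}+o(X).
\end{multline*}
\end{theo}

Combining this with (\ref{smithdensity}) gives the whole $2$-adic law.

\begin{coro}\label{law}
If $a\not\equiv 0\pmod{2^k}$, then $H(D)\equiv a\pmod{2^k}$ with density
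$$2^{1-k}\prod_{i>\ord_2a}(1-2^{-i}).$$
\end{coro}

\begin{rema}\
\begin{enumerate}
\item By \cite{fw}, Corollary \ref{law} says that $H(D)$ has the limiting distribution of the determinant of a large Haar-random matrix over $\Z_2$.
\item Smith's theorem is used in Corollary \ref{law} but not in Theorem \ref{maintheorem}.
\item The proof uses the fact that a typical $D$ has many prime factors. It says nothing about prime discriminants, and we obtain no rate of convergence.
\end{enumerate}
\end{rema}

To prove Theorem \ref{maintheorem}, we let some of the prime factors of $D$ vary in a finite product set, called a grid (Section \ref{sec:grids}). The class numbers in a grid are interpolated by a Stickelberger element. By the equivariant class number formula, this element is a determinant times a unit of a group ring. In Sections \ref{sec:stick} through \ref{sec:mod2} we deduce that $H(D)=u\det R$, where $R$ is a $2$-adic lift of a R\'edei matrix. The unit $u$ is unknown, but its differences of order $3s$ are divisible by $2^{3s}$. Those of $\det R$ are in general divisible only by $2^s$, and their leading digit is a polynomial in R\'edei's triple symbols. Thus $u$ is invisible in this digit. Section \ref{sec:crit} turns this observation into a criterion for equidistribution, and the last two sections verify the criterion for most grids.

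Several ingredients are borrowed. The use of grids, and of alternating sums over the cubes inside them, is due to Smith \cite{smith}. The description of class groups and R\'edei symbols by Fox derivatives is due to Morishita \cite{morishita}. Interpolation of $L$-values over tame characters is the theme of Kriz--Nordentoft \cite{kn}. Far stronger estimates for sums of R\'edei symbols than the one needed here are proven by Koymans--Smith \cite{ks}.

\section{Grids and R\'edei symbols}\label{sec:grids}

We write $[b/p]\in\F_2$ for the additive Legendre symbol. Fix a fundamental discriminant $-d<0$ having prime factors in each of the classes $1,3,5$ modulo $8$. Let $\PP$ be the set of its odd prime factors, and let $p_0$ be the least of these that is $1$ modulo $8$. For a prime $\ell\equiv 1\pmod 8$ not dividing $d$, put
$$b(\ell)=([\ell/p])_{p\in\PP}\in\F_2^{\PP}.$$
The sum of the coordinates of a vector $b$ is denoted by $|b|$.

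Fix $M\geq 1$. A \emph{type} consists of vectors $b_1,\dots,b_M\in\F_2^\PP$ and elements $C_{ij}=C_{ji}\in\F_2$ for $i\neq j$. A tuple $x=(x_1,\dots,x_M)$ of distinct primes as above has this type if $b(x_i)=b_i$ and $[x_i/x_j]=C_{ij}$. We set $D_x=dx_1\cdots x_M$ and let $\chi_x$ be the quadratic character of $\Q(\sqrt{-D_x})$.

\begin{defi}
A \emph{grid} of side $N$ and of a given type is a product $\XX=\XX_1\times\cdots\times\XX_M$ of disjoint lists of $N$ distinct primes, such that every $x\in\XX$ has this type and
$$[\ell/\ell']=1+|b_i|+\sum_{j\neq i}C_{ij}\quad\mbox{for distinct }\ell,\ell'\in\XX_i.$$
\end{defi}

The last condition ensures that
\begin{equation}\label{inert}
\chi_x(\ell)=-1\quad\mbox{whenever }x\in\XX,\ \ell\in\XX_i,\ \ell\neq x_i.
\end{equation}

We recall the special case of R\'edei's symbol that we need (see \cite{stevenhagen}). Let $a,b,c>1$ be pairwise coprime square-free products of primes congruent to $1$ modulo $8$, each a square modulo every prime factor of the other two. There is a dihedral octic field $E_{a,b}\supseteq\Q(\sqrt a,\sqrt b)$ that is cyclic over $\Q(\sqrt{ab})$ and unramified over it at all finite primes. The Frobenius of a prime dividing $c$ lies in the center $\F_2$ of its Galois group, and $[a,b,c]\in\F_2$ is the sum of these Frobenius elements. It does not depend on the choice of $E_{a,b}$. By R\'edei's reciprocity law, it is symmetric in $a,b,c$.

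In particular, if $x,x'\in\XX$ differ in three distinct coordinates $i,j,l$, then
$$\mu_{ijl}=[x_ix_i',\,x_jx_j',\,x_lx_l']$$
is defined and is symmetric in its indices.

\section{Some results on Stickelberger elements}\label{sec:stick}

Fix a grid $\XX$. Let $L$ be generated over $\Q$ by $\sqrt{-d}$ and the square roots of the primes in the $\XX_i$. Let $G$ be its Galois group, and let $\Lambda=\Z_2[G]$, a local ring. Write $S_0$ for the set of odd primes ramified in $L$, and put $S_1=S_0\cup\{2\}$. If $2$ splits in $\Q(\sqrt{-d})$, then it splits completely in $L$. We call this the \emph{split case} and put $S=S_0$. Otherwise we put $S=S_1$.

Choose a prime $q\equiv 5\pmod 8$ outside $S_0$ modulo which every $p\in S_0$ is a square. Let $L_q^\times$ be the group of elements of $L^\times$ congruent to $1$ at every place above $q$. It is torsion-free. Define
$$\Sel_S=\{\xi\in L_q^\times\otimes\Q_2/\Z_2\ |\ \ord_w\xi=0\mbox{ for all finite }w\mbox{ not above }S\}.$$
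The Stickelberger element $\theta\in\Z[G]$ is characterized by
$$\chi(\theta)=(1-\chi(q)q)\,L(0,\chi)\prod_{\ell\in S}(1-\chi(\ell))$$
for all characters $\chi$ of $G$.

\begin{theo}[Burns--Greither, Flach, Burns--Kurihara--Sano]\label{etnc}
The Fitting ideal over $\Lambda$ of the Pontryagin dual of $\Sel_S$ is generated by $\theta$.
\end{theo}

This is the case $r=0$, $T=\{q\}$ of Theorem 1.5(i) of \cite{bks}, tensored with $\Z_2$. The leading term conjecture assumed there is a theorem for abelian extensions of $\Q$, by \cite{bg} and, at the prime $2$, by \cite{flach}. The involution appearing in \cite{bks} is trivial here because $G$ has exponent $2$.

We now find a presentation of this module. Let $\Pi$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $S_1$ and $\infty$. Let $\kappa$ be the $2$-adic cyclotomic character, and define $\rho:\Pi\to\Lambda^\times$ by $\rho(\sigma)=\kappa(\sigma)\,\sigma|_L$. The $\Lambda$-module $W=\mathrm{Map}(G,\mu_{2^\infty})$ is the Pontryagin dual of $\Lambda$, and $\Pi$ acts on it through $\rho$. Choose in $\Pi$ a complex conjugation $c$, an arithmetic Frobenius $g$ at a place $\mathfrak q$ of $\overline\Q$ above $q$, and a generator $\tau_p$ of inertia at each $p\in S_0$.

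\begin{lemm}\label{kummer}
The $\Lambda$-module $\Sel_{S_1}$ is isomorphic to the module of cocycles $f:\Pi\to W$ with $f(g)=0$.
\end{lemm}
\begin{proof}
Given $a\otimes 2^{-n}\in\Sel_{S_1}$, let $\alpha\in(L\otimes\overline\Q)^\times=\mathrm{Map}(G,\overline\Q^\times)$ be the unique $2^n$-th root of $a$ that is congruent to $1$ at $\mathfrak q$. The cocycle $f(\sigma)=\sigma\alpha/\alpha$ factors through $\Pi$ and is trivial at $g$. If $f$ is trivial, then $\alpha\in L_q^\times$ and $a\otimes2^{-n}=0$.

Conversely, Hilbert's Theorem 90 writes any cocycle as $\sigma\alpha/\alpha$. If it is trivial at $g$, then $\alpha$ is fixed by the decomposition group of $\mathfrak q$ and so lies in $(L\otimes\Q_q)^\times$. After multiplying by an element of $L^\times$, we may assume that $\alpha$ is congruent to $1$. Then $a=\alpha^{2^n}$ lies in $L_q^\times$ for large $n$. Since $f$ is unramified outside $S_1$, we have $a\otimes 2^{-n}\in\Sel_{S_1}$.
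\end{proof}

The elements $c,g,\tau_p$ are dual to the Kummer classes $-1,2,p$, so they generate $\Pi$ minimally. Let $F$ be the free pro-$2$ group on these symbols. For $p\in S_0$, choose $y_p\in F$ lifting a Frobenius at $p$ that fixes $\sqrt p$, in such a way that
$$r_p=y_p\tau_py_p^{-1}\tau_p^{-p}$$
is trivial in $\Pi$. Let $r_2\in F$ be obtained in the same way from the single defining relation of the maximal pro-$2$ quotient $\Pi_2$ of the Galois group of $\Q_2$, and put $r_\infty=c^2$.

The group $H^2(\Pi,\F_2)$ injects into $\mathrm{Br}(\Z[1/S_1])[2]$. It therefore injects into the sum of the local groups at $S_1\cup\{\infty\}$, even when one place is omitted. By \cite[Chapter 6]{koch}, the kernel of $F\to\Pi$ is normally generated by the $r_p$ for $p\in S_0$ together with either one of $r_2$ and $r_\infty$.

A cocycle $f:F\to W$ may take arbitrary values on the generators $\gamma$, and then $f(\sigma)=\sum_\gamma\rho(\partial\sigma/\partial\gamma)f(\gamma)$. Here $\partial\sigma/\partial\gamma\in\Z_2[\![F]\!]$ is the Fox derivative, which we also regard as a measure on $F$. Let $e_\gamma$ denote the standard row vectors.

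\begin{lemm}\label{fox}
There is a row vector $\zeta$ over $\Lambda$ such that the matrix $A$ with rows $\zeta$ and $(\rho(\partial r_p/\partial\gamma))_\gamma$, for $p\in S_0$, has the following properties.
\begin{enumerate}
\item[(a)] It annihilates the column vector $(\rho(\gamma)-1)_\gamma$.
\item[(b)] The minor obtained by deleting the column $g$ lies in $\Lambda^\times\theta$.
\item[(c)] In the split case, $\zeta\equiv e_g$ modulo the maximal ideal of $\Lambda$. Otherwise $\zeta=(1+\rho(c))e_c$.
\end{enumerate}
\end{lemm}
\begin{proof}
Outside the split case, let $\zeta$ be the row attached to $r_\infty$.

In the split case we use $r_2$, and we first check that its row is zero. Let $F_2$ be the free group in a minimal presentation of $\Pi_2$, let $N_2$ be the kernel of $F_2\to\Pi_2$, and put $W'=W[2^n]$. There is an exact sequence
$$H^1(F_2,W')\longrightarrow\mathrm{Hom}(N_2,W')^{\Pi_2}\longrightarrow H^2(\Pi_2,W')\longrightarrow 0.$$
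Evaluation at the relation embeds the middle term in $W'$. Since $W'$ is locally a sum of copies of $\mu_{2^n}$, the group $H^2(\Pi_2,W')$ has order $|W'|$. The first map is therefore zero, as claimed.

Still in the split case, consider the $\Lambda$-linear map
$$Z^1(\Pi,W)\longrightarrow L^\times\otimes\Q_2/\Z_2\longrightarrow\bigoplus_{w\mid 2}\Q_2/\Z_2\cong W$$
given by Kummer theory and the valuations above $2$. As $W$ is injective with endomorphism ring $\Lambda$, this map is given by a row vector $\zeta$. It kills coboundaries. It also kills the Kummer characters of $-1$ and of the $p\in S_0$, but not that of $2$. This proves (c).

In both cases (a) holds because $A$ kills coboundaries. By Lemma \ref{kummer}, deleting the column $g$ leaves a square presentation matrix for the dual of $\Sel_S$. Now (b) follows from Theorem \ref{etnc}, since two generators of a principal ideal in a local ring differ by a unit.
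\end{proof}

\section{Interpolation of class numbers}\label{sec:interp}

For $x\in\XX$, view $\chi_x$ as a homomorphism $\Lambda\to\Z_2$ and put $\rho_x=\chi_x\circ\rho=\kappa\chi_x$. For a cocycle $f$ on $F$ we have
$$f(r_p)=(1-\rho(\tau_p))f(y_p)+\bigl(\rho(y_p)-1-\rho(\tau_p)-\cdots-\rho(\tau_p)^{p-1}\bigr)f(\tau_p).$$
If $p\nmid D_x$, then by (\ref{inert}) the row $p$ of $\chi_x(A)$ is $-2p\,e_{\tau_p}$. If $p\mid D_x$, it is twice the vector
\begin{equation}\label{row}
\bigl(\rho_x(\partial y_p/\partial\gamma)\bigr)_\gamma+\frac{\chi_x(y_p)p-1}{2}\,e_{\tau_p}.
\end{equation}

Let $R(x)$ be the square matrix over $\Z_2$ with the rows (\ref{row}) for $p\in\PP$ and for $p=x_1,\dots,x_M$, and with the columns $g$, $\tau_p$ for $p\in\PP\setminus\{p_0\}$, and $\tau_{x_1},\dots,\tau_{x_M}$. In the split case we include also the row $\chi_x(\zeta)$ and the column $c$. The row and column belonging to $x_i$ are labeled $i$ and called \emph{variable}. The others are called \emph{fixed}.

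\begin{prop}\label{det}
There is $\upsilon\in\Lambda^\times$ such that, for all $x\in\XX$,
$$H(D_x)=u(x)\det R(x),\qquad u(x)=\chi_x(\upsilon)/(x_1\cdots x_M).$$
\end{prop}
\begin{proof}
Write $A^\gamma$ for $A$ with the column $\gamma$ deleted. By Lemma \ref{fox}(a),
$$(\rho(\tau_{p_0})-1)\det A^g=\pm(\rho(g)-1)\det A^{\tau_{p_0}}.$$
We have $\rho_x(\tau_{p_0})=-1$, $\rho_x(g)=\chi_x(q)q$, and $L(0,\chi_x)=h(D_x)$. Lemma \ref{fox}(b) and (\ref{inert}) thus give
$$\det\chi_x(A^{\tau_{p_0}})=\chi_x(\upsilon')\,2^{1+M(N-1)+\iota}\,h(D_x)$$
for some $\upsilon'\in\Lambda^\times$. Here $\iota=1$ if $2$ is inert in $\Q(\sqrt{-d})$, and $\iota=0$ otherwise.

Expand the left side along the $M(N-1)$ rows $-2\ell\,e_{\tau_\ell}$ and, outside the split case, along the row $\chi_x(\zeta)=2e_c$. Then remove a factor of $2$ from the row of each odd prime dividing $D_x$. Whether $2$ is split, inert, or ramified, the result is
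$$\pm\,2^{M(N-1)+t(D_x)+\iota}\det R(x)\prod_{\ell\in S_0,\ \ell\nmid D_x}\ell.$$
The sign is independent of $x$, since the same primes are removed from the rows and from the columns. The last product is an odd constant divided by $x_1\cdots x_M$.
\end{proof}

Let $\overline R$ be the reduction of $R(x)$ modulo $2$. Modulo $2$, the mass of $\partial y_p/\partial\gamma$ is the value at $y_p$ of the Kummer character dual to $\gamma$. So the entries of $\overline R$ in the row of a prime $p$ are
\begin{equation}\label{entries}
[-1/p],\qquad[2/p],\qquad[p'/p],\qquad[(D_x/p)/p]
\end{equation}
in the columns $c$, $g$, $\tau_{p'}$ with $p'\neq p$, and $\tau_p$, respectively. In particular, $\overline R$ depends only on $d$ and the type.

We next study how $R(x)$ varies to higher order. Choose disjoint nonempty subsets $\Delta_1,\dots,\Delta_e$ of $\{1,\dots,M\}$, called \emph{directions}, and points $x,x'\in\XX$ that differ at every index lying in a direction. The associated \emph{cube} is the map $\{0,1\}^e\to\XX$ that sends $z$ to the point obtained from $x$ by replacing $x_i$ with $x_i'$ whenever $i\in\Delta_\nu$ and $z_\nu=1$.

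A $\Z_2$-valued function on the cube is uniquely of the form $\sum_Jc_Jz^J$, where $J\subseteq\{1,\dots,e\}$ and $z^J=\prod_{\nu\in J}z_\nu$. Let $\OO$ be the ring of functions with
$$\ord_2c_J\geq|J|/3\quad\mbox{for all }J.$$
The functions for which all these inequalities are strict form an ideal. We write $f^\natural$ for the class of $f\in\OO$ modulo this ideal. The quotient is an $\F_2$-algebra with basis $\varepsilon_J=(2^{|J|/3}z^J)^\natural$, for $|J|$ divisible by $3$. The product $\varepsilon_J\varepsilon_{J'}$ is $\varepsilon_{J\cup J'}$ if $J\cap J'=\emptyset$, and is zero otherwise. An element of $\OO$ with $c_\emptyset$ odd is a unit.

For indices $i,j,l$ lying in three distinct directions, let $\varepsilon_{ijl}$ be the basis element attached to those directions. For other triples, terms involving $\varepsilon_{ijl}$ are understood to be zero.

\begin{prop}\label{symbol}
On any cube, $u$ and the entries of $R$ lie in $\OO$. We have $u^\natural=1$ and $R^\natural=\overline R+E$, where $E$ vanishes in the fixed rows and columns and
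$$E_{ij}=\sum_l\mu_{ijl}\,\varepsilon_{ijl}.$$
\end{prop}
\begin{proof}
Write the character of $\Q(\sqrt\ell)$ as $1-2\delta_\ell$, with $\delta_\ell$ valued in $\{0,1\}$. Let $\chi_0$ be the character of $\Q(\sqrt{-d})$. Then
\begin{equation}\label{expand}
\chi_x=\chi_0\sum_{I\subseteq\{1,\dots,M\}}(-2)^{|I|}\prod_{l\in I}\delta_{x_l}.
\end{equation}
A function that is divisible by $2^n$ and depends on fewer than $3n$ coordinates has class zero. Applying (\ref{expand}) to $\upsilon$ therefore gives $u^\natural=1$.

Now apply (\ref{expand}) to an entry of $R$. The term indexed by $I$ is divisible by $2^{|I|}$. It depends only on the coordinates in $I$ and on those that label the row and the column. The term $I=\emptyset$ is constant modulo $2$ and depends on at most two coordinates. The same holds for the second summand of (\ref{row}), since $\chi_x(y_p)$ is determined by the type. These terms contribute $\overline R$. The terms with $|I|\geq2$ contribute nothing, because $|I|+2<3|I|$.

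A term $I=\{l\}$ can contribute only to an entry $(i,j)$ with $i,j,l$ in three distinct directions. It contributes $\varepsilon_{ijl}$ times the sum modulo $2$ of $\int\delta_{x_l}\,d(\partial y_{x_i}/\partial\tau_{x_j})$ over the eight choices of these three coordinates. Put $a=x_lx_l'$ and $b=x_jx_j'$, and let $\delta_a,\delta_b:F\to\F_2$ be their Kummer characters. The sum in question is $\eta(y_{x_i})+\eta(y_{x_i'})$, where
$$\eta(\sigma)=\int\delta_a\,d\bigl(\partial\sigma/\partial\tau_{x_j}+\partial\sigma/\partial\tau_{x_j'}\bigr)\in\F_2.$$

The product rule gives $\eta(\sigma\sigma')=\eta(\sigma)+\eta(\sigma')+\delta_a(\sigma)\delta_b(\sigma')$, and $\eta$ vanishes on the generators. So $\delta_a,\delta_b,\eta$ are the entries of a homomorphism from $F$ onto the unipotent upper triangular group in $\GL_3(\F_2)$. This homomorphism kills $c$ and the $\tau_p$ with $p\nmid ab$. For $p\mid ab$, the image of $\tau_p$ has order $2$ and commutes with that of $y_p$, because $a$ and $b$ are squares modulo each other's prime factors. Hence it factors through $\Pi$.

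A decomposition group at $2$ has central image. We can therefore remove the ramification at $2$ by adding to $\eta$ the Kummer character of one of $\pm1,\pm2$, and this does not change $\eta$ at $y_{x_i}$ or $y_{x_i'}$. The field cut out is then a choice of $E_{a,b}$, so the sum is $\mu_{ijl}$.
\end{proof}

\section{Comments on the matrix $R$ modulo $2$}\label{sec:mod2}

In this section we replace $R$ by a matrix of bounded size. Up to a bounded number of rows and columns, $\overline R$ is R\'edei's matrix for $-D_x$. The corank of the latter exceeds the $4$-rank $r_4(D_x)$ of the class group by one (see \cite{stevenhagen}). Thus
\begin{equation}\label{corank}
\mathrm{corank}\,\overline R\leq r_4(D_x)+O(1)
\end{equation}
with an absolute constant.

Regard $\overline R$ as a bilinear form in vectors $v$ and $w$ indexed by its rows and columns, and set $w_{p_0}=0$. By (\ref{entries}), this form is
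$$\Psi(v,w)+\sum_{p\in\PP}\sum_ib_i(p)(v_p+v_i)(w_p+w_i)+\sum_{i<j}C_{ij}(v_i+v_j)(w_i+w_j),$$
where $\Psi$ involves only the fixed coordinates and depends only on $d$.

Put $m=M-1$. Add the rows $1,\dots,m$ to the row $M$, do the same for the columns, and from now on count the index $M$ as fixed. Let $\VV$ and $\VV'$ be the spaces of fixed row and column coordinates. Define surjections from them to $\F_2^\PP$ by $\hat v=(v_p+v_M)_p$ and $\hat w=(w_p+w_M)_p$. With $\sigma=b_1+\cdots+b_M$, the form becomes
\begin{equation}\label{form}
\Phi(v,w)+\sum_{i\leq m}\bigl(v_i\ip{b_i,\hat w}+w_i\ip{b_i,\hat v}\bigr)+\sum_{i,j\leq m}C'_{ij}v_iw_j.
\end{equation}
Here $\Phi(v,w)=\Psi(v,w)+\sum_p\sigma(p)\hat v_p\hat w_p$ is a form on $\VV\times\VV'$. The matrix $C'$ is symmetric, with $C'_{ij}=C_{ij}$ for $i\neq j$ and $C'_{ii}=|b_i|+\sum_{j\leq M,\,j\neq i}C_{ij}$. Note that $\Phi$ is the matrix $\overline R$ for a single variable prime $\ell$ with $b(\ell)=\sigma$.

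Let $r_1$ be the corank of $\Phi$. Choose bases of its two kernels, and complements $\VV_0\subseteq\VV$ and $\VV_0'\subseteq\VV'$ to them, depending only on $d$ and $\sigma$. Define an endomorphism $\Theta$ of $\F_2^\PP$ by $\Theta b=\hat w$, where $w\in\VV_0'$ satisfies $\Phi(v,w)=\ip{b,\hat v}$ for all $v\in\VV_0$.

\begin{lemm}\label{nondeg}
The maps $v\mapsto\hat v$ and $w\mapsto\hat w$ are injective on the kernels of $\Phi$. If $n_3$ of the primes in $\PP$ are congruent to $3$ modulo $4$, then $\Theta+\Theta^T$ has rank at least $n_3-2r_1-11$.
\end{lemm}
\begin{proof}
If $\hat w=0$, then $w$ is supported on the columns $c$ and $g$, because $w_{p_0}=0$. These columns are independent, as one sees from the rows of primes congruent to $3$ and $5$ modulo $8$.

If $\hat v=0$, then $v$ is a combination of the sum of all the prime rows and, in the split case, the row $\zeta\equiv e_g$. Write the square-free part of $D_x$ as $2^\epsilon D'$ with $D'$ odd. By quadratic reciprocity, the sum of the prime rows has the entries
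$$[-1/D'],\qquad[2/D'],\qquad\epsilon[2/p]+[-1/p]\bigl([-1/D']+1\bigr)$$
in the columns $c$, $g$, $\tau_p$. We find a nonzero entry as follows.
\begin{itemize}
\item If $\epsilon=1$, use a prime $p\equiv5\pmod 8$.
\item If $\epsilon=0$ and $D'\equiv 1\pmod 4$, use a prime $p\equiv 3\pmod 8$.
\item If $\epsilon=0$ and $D'\equiv3\pmod 8$, use the column $g$.
\item In the split case, use the column $c$, in which $\zeta$ vanishes modulo $2$.
\end{itemize}
This proves the first claim.

There is a matrix $B$ indexed by $\PP$, with off-diagonal entries $[p'/p]$, such that the form $\Phi(v,w)-\hat v^TB\hat w$ has rank at most $5$. The image of $\VV_0$ in $\F_2^\PP$ has codimension at most $r_1$, so $B\Theta-1$ has rank at most $r_1+5$. Hence $B(\Theta+\Theta^T)B^T$ differs from $B+B^T$ by a matrix of rank at most $2r_1+10$. By quadratic reciprocity, $B+B^T$ has rank at least $n_3-1$.
\end{proof}

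Lift our changes of basis to constant matrices of determinant $1$ over $\Z_2$ and apply them to $R(x)$. The block belonging to $\VV_0\times\VV_0'$ is invertible. Let $\widetilde R(x)$ be its Schur complement, a square matrix of size $r_1+m$. By (\ref{form}), its reduction is
\begin{equation}\label{sigma}
\Sigma=\begin{pmatrix}0&\ip{b_j,\hat v}\\ \ip{b_i,\hat w}&C'_{ij}+\ip{b_i,\Theta b_j}\end{pmatrix},
\end{equation}
where $v$ and $w$ run over the chosen bases of the kernels of $\Phi$.

\begin{coro}\label{reduced}
We have $H(D_x)=\tilde u(x)\det\widetilde R(x)$, where $\tilde u$ takes values in $\Z_2^\times$. On any cube, $\tilde u^\natural=1$ and $\widetilde R^\natural=\Sigma+E$, with $(E_{ij})_{i,j\leq m}$ placed in the lower right block.
\end{coro}
\begin{proof}
Since $\mu_{ijl}$ is symmetric, every row sum and column sum of $E$ is zero. So after the changes of basis, $E$ still vanishes in all the fixed rows and columns, including those labeled $M$. Now apply Propositions \ref{det} and \ref{symbol}.
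\end{proof}

\section{A criterion for equidistribution on a grid}\label{sec:crit}

We use the following consequence of the Cauchy--Schwarz inequality, familiar from the theory of box norms \cite{gowers}. If $f$ is a function from a finite product $\Omega_1\times\cdots\times\Omega_e$ to $\mathbb R/\Z$, then
\begin{equation}\label{box}
\bigl|\EE\exp(2\pi if)\bigr|^{2^e}\leq\EE\exp(2\pi i\,\nabla f).
\end{equation}
On the right, two points are chosen independently in each factor, and $\nabla f$ is the alternating sum of $f$ over the resulting $2^e$ points. By convexity, the same holds if $f$ depends on further variables that are averaged on both sides.

Let $r$ be the corank of $\Sigma$. A \emph{bordering} is a pair of matrices $U$ and $V$ with entries $0$ and $1$, having $r$ columns and $r$ rows respectively, such that
$$R^\sharp(x)=\begin{pmatrix}\widetilde R(x)&U\\V&0\end{pmatrix}$$
is invertible modulo $2$. The inverse modulo $2$ then has the shape
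$$\begin{pmatrix}Q&K\\K'&0\end{pmatrix}.$$
Here the columns of $K$ and the rows of $K'$ are bases of the two kernels of $\Sigma$, and $Q$ has the same rank as $\Sigma$. Let $Z(x)$ be the lower right $r\times r$ block of $R^\sharp(x)^{-1}$, and put $\omega(x)=\tilde u(x)\det R^\sharp(x)$. Jacobi's identity for complementary minors gives
\begin{equation}\label{jacobi}
H(D_x)=\omega(x)\det Z(x),\qquad(\omega(x),Z(x))\in\Z_2^\times\times2M_r(\Z_2).
\end{equation}

To show that $(\omega,Z)$ is nearly uniform modulo $2^k$ on a grid, it suffices to show that the averages
$$\phi(s,\alpha,\beta)=\EE_{x\in\XX}\exp\Bigl(\frac{2\pi i}{2^{s+1}}\Bigl(\alpha\,\omega(x)+\sum_{a,b}\beta_{ab}Z_{ab}(x)\Bigr)\Bigr)$$
are small for $1\leq s<k$ and for integers $\alpha,\beta_{ab}$ that are not all even.

Fix such data and an integer $n\geq1$. Put $m_0=(2n+1)k$ and suppose that $m\geq m_0$. Inside $\{1,\dots,m_0\}$, choose $3s$ directions $I_\nu$, $J_\nu$, $\{l_\nu\}$ for $1\leq\nu\leq s$, with $|I_\nu|=|J_\nu|=n$. Let $P$ be the coefficient of $\varepsilon_{\{1,\dots,3s\}}$ in
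$$\alpha\det(1+QE)+\sum_{a,b}\beta_{ab}\bigl(K'E(QE)^{s-1}K\bigr)_{ab}.$$
We regard $P$ as a polynomial over $\F_2$ in the variables $\mu_{ijl}$, one for each unordered triple, and the variables $Q_{ij}$, $K_{ib}$, $K'_{aj}$, where $i,j,l\leq m_0$.

\begin{prop}\label{criterion}
With the average taken over all cubes in $\XX$ having these directions,
$$|\phi(s,\alpha,\beta)|^{8^s}\leq\EE\,(-1)^P+2m_0/N.$$
\end{prop}
\begin{proof}
On a cube, the function $f=\alpha\omega+\sum\beta_{ab}Z_{ab}$ lies in $\OO$. By Corollary \ref{reduced} and the geometric series,
$$\omega^\natural=\det(1+QE),\qquad Z^\natural=\sum_{j\geq1}K'E(QE)^{j-1}K.$$
The alternating sum of $f$ over the cube is, up to sign, its coefficient $c_{\{1,\dots,3s\}}$. It is therefore congruent to $2^sP$ modulo $2^{s+1}$. Now apply (\ref{box}) with one factor for each direction. The pairs $x,x'$ that agree at some index in a direction have proportion at most $m_0/N$.
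\end{proof}

\begin{lemm}\label{bias}
If the variables of $P$ are independent and uniform, then
$$|\EE\,(-1)^P|^{2^{2s+1}}\leq 2s\cdot2^{-n}.$$
\end{lemm}
\begin{proof}
Suppose that a polynomial has degree at most $e$, and choose $e$ disjoint blocks of variables. Differencing once in each block leaves only the part that is multilinear in these blocks. By (\ref{box}), the $2^e$-th power of the bias of the polynomial is at most the bias of this multilinear part.

Define $n\times n$ blocks
$$E_\nu=(\mu_{ijl_\nu})_{i\in I_\nu,\,j\in J_\nu},\qquad Q_\nu=(Q_{ji})_{j\in J_\nu,\,i\in I_{\nu+1}},$$
where $I_{s+1}=I_1$.

Suppose first that all $\beta_{ab}$ are even. Then $P$ has degree at most $2s$, and we use all the $E_\nu$ and $Q_\nu$. Expand $\det(1+QE)$ as the sum of the products $\det Q_{JI}\det E_{IJ}$. Consider a monomial containing one variable from each block. Its $Q$-factors force $I$ to meet each $I_\nu$ once and $J$ to meet each $J_\nu$ once. The variable from $E_\nu$ must then come from the entry of $E$ with row in $I_\nu$ and column in $J_\nu$. So the multilinear part is
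$$\mathrm{tr}(E_1Q_1E_2\cdots E_sQ_s).$$

If some $\beta_{ab}$ is odd, then $P$ has degree at most $2s+1$. We replace the block $Q_s$ by two blocks: the rows $K_*$ of $K$ indexed by $J_s$, and the columns $K'_*$ of $K'$ indexed by $I_1$. The order of the factors is again forced, and the multilinear part is
$$\mathrm{tr}(E_1Q_1E_2\cdots E_sK_*\beta^TK'_*).$$

In either case, the bias of the multilinear part is the probability that the product following $E_1$ is zero. This product is built from a fixed nonzero matrix by at most $2s$ multiplications by independent uniform matrices. Each of them annihilates a nonzero matrix with probability at most $2^{-n}$.
\end{proof}

\section{Covering the discriminants by grids}\label{sec:cover}

In this section $M$ and $N$ are fixed, $X\to\infty$, and ``asymptotically uniform'' refers to total variation distance. We use the bilinear estimate \cite[Lemma 15]{fk}: for coefficients of modulus at most $1$ supported on odd square-free integers,
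\begin{equation}\label{bilinear}
\sum_{a\leq T}\sum_{b\leq T'}\alpha_a\beta_b\left(\frac ab\right)\ll TT'\bigl(T^{-1/3}+T'^{-1/3}\bigr).
\end{equation}

Put $c_i=4^{i-M-1}$. The $i$-th \emph{range} is the set of primes $\ell\equiv1\pmod 8$ with
$$(\log X)^{c_i}<\log\ell\leq(\log X)^{2c_i}.$$
Let $\lambda_i$ be the sum of their reciprocals, so that $\lambda_i\to\infty$. Let $t_i(D)$ be the number of them that divide $D$. A product of at most $2M$ of these primes is $X^{o(1)}$, so expanding the square gives
\begin{equation}\label{turan}
\sum_{D\leq X}\Bigl(\prod_i\frac{t_i(D)}{\lambda_i}-1\Bigr)^2=o(X),
\end{equation}
even with the sum taken over all positive integers.

Cut each range into intervals whose endpoints have ratio between $1+1/\log X$ and $1+3/\log X$. A \emph{box} consists of the sets of primes $Y_1,\dots,Y_M$ in one interval from each range, together with a fundamental discriminant $-d$ satisfying $0<d\leq X/(z_1\cdots z_M)$. Here $z_i$ is the left endpoint of the $i$-th interval. Choose a box with probability proportional to $\prod|Y_i|$, and then choose $x\in\prod Y_i$ uniformly. By (\ref{turan}), $D_x$ is asymptotically uniform among the $D\leq X$ for which $-D$ is a fundamental discriminant.

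Call a box \emph{good} if the following hold.
\begin{itemize}
\item No prime in any $Y_i$ divides $d$.
\item $d$ has at most $2\log\log X$ prime factors, and at least $\log\log\log X$ in each odd class modulo $8$.
\item For each $i$ and each odd divisor $d'>1$ of $d$, we have $\bigl|\sum_{\ell\in Y_i}(\frac{\ell}{d'})\bigr|\leq|Y_i|(\log X)^{-3}$.
\end{itemize}

\begin{lemm}\label{goodbox}
A box is good with probability $1-o(1)$.
\end{lemm}
\begin{proof}
Fix the $Y_i$. The first condition fails with probability $o(1)$ because $\sum_{\ell\in Y_i}1/\ell=o(1)$. The same holds for the second, by the Tur\'an--Kubilius inequality.

By the Siegel--Walfisz theorem, a square-free $d'$ that violates the third inequality exceeds $(\log X)^{24}$. We have $|Y_i|\gg z_i(\log X)^{-2}$. So by (\ref{bilinear}), the number of such $d'$ in an interval $(T,2T]$ is
$$\ll T(\log X)^5\bigl(T^{-1/3}+z_i^{-1/3}\bigr)\ll T(\log X)^{-3}.$$
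The sum of the reciprocals of those up to $X$ is therefore $o(1)$.
\end{proof}

\begin{prop}\label{cover}
The following hold uniformly over good boxes.
\begin{enumerate}
\item[(a)] The type of a uniform $x\in\prod Y_i$ is asymptotically uniform.
\item[(b)] Fix a type, and choose uniformly a grid of this type and of side $N$ with $\XX_i\subseteq Y_i$. The point in any given position of the grid is asymptotically uniform among the points of $\prod Y_i$ of this type.
\item[(c)] In the same random grid, take points $x,x'$ in two given positions that differ in every coordinate. Then $(\mu_{ijl})_{i<j<l}$ is asymptotically uniform.
\end{enumerate}
\end{prop}
\begin{proof}
By Fourier inversion, each set $Y_i(b)=\{\ell\in Y_i\ |\ b(\ell)=b\}$ has $(1+o(1))2^{-|\PP|}|Y_i|$ elements. This is at least $z_i(\log X)^{-4}$.

Choose $N$ primes independently from each $Y_i(b_i)$. They are distinct with probability $1-o(1)$. Consider a nonempty product of Legendre symbols between distinct pairs of them. Fix all the primes except one pair that occurs, and apply (\ref{bilinear}) to that pair. We find that the product has mean $o(1)$. This proves (a). It also shows that the chosen primes form a grid of a given type with probability $2^{-\binom{MN}2}+o(1)$.

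The estimate persists if we insert a bounded function of a single point $x$, provided that the product contains a pair that is not a pair of coordinates of $x$. Expanding the conditions on such pairs into characters, we obtain (b).

For (c), let $\mathcal T$ be a nonempty set of triples. We must show that $(-1)^{\sum_{\mathcal T}\mu_{ijl}}$, times the indicator of forming a grid, has mean $o(1)$. Let $l$ be the largest index occurring in $\mathcal T$. Put $\ell=x_l$, let $\mathbf p$ be the list of all the chosen primes with index less than $l$, and fix the remaining primes. We may restrict to those $\mathbf p$ whose entries satisfy the grid conditions among themselves.

The function to be averaged then has the form $\alpha(\mathbf p)\beta(\ell)\varphi_{\mathbf p}(\ell)$ with $|\alpha|,|\beta|\leq1$. Here $\varphi_{\mathbf p}(\ell)$ is zero unless $\ell$ has the prescribed symbols with the entries of $\mathbf p$. When it does, $\varphi_{\mathbf p}(\ell)$ is the product of the Frobenius signs of $\ell$ in the fields $E_{x_ix_i',x_jx_j'}$ for $(i,j,l)\in\mathcal T$. By the Cauchy--Schwarz inequality in $\ell$, it suffices to show that
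\begin{equation}\label{cheb}
\frac1{z_l}\sum_{\ell\in Y_l}\varphi_{\mathbf p}(\ell)\varphi_{\mathbf p'}(\ell)
\end{equation}
is smaller than any power of $\log X$ on average over $\mathbf p$ and $\mathbf p'$. The pairs $\mathbf p,\mathbf p'$ with a common entry have proportion $O((\log X)^4/z_1)$, and we discard them.

Let $L'$ be the compositum of $\Q(\mu_8)$ and all the quadratic and dihedral fields that define $\varphi_{\mathbf p}$ and $\varphi_{\mathbf p'}$. Its Galois group is a $2$-group of bounded order. By our choice of ranges, $\log|\mathrm{disc}\,L'|\ll\sqrt{\log z_l}$. The summand of (\ref{cheb}), times the indicator of $\ell\equiv 1\pmod 8$, is a class function of Frobenius in $L'$.

For $(i,j,l)\in\mathcal T$, consider the commutator of inertia generators at the entries $x_i$ and $x_j$ of $\mathbf p$. It is the nontrivial central element on $E_{x_ix_i',x_jx_j'}$. It is trivial on each of the other fields, since at least one of the two primes is unramified there. Multiplication by this commutator therefore changes the sign of our class function. It follows that the class function is a bounded combination of irreducible characters $\psi$ of degree at least $2$.

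These characters are monomial, so their Artin $L$-functions are entire Hecke $L$-functions. A zero of one of them is a multiple zero of $\zeta_{L'}$. Since an exceptional zero of $\zeta_{L'}$ is simple, they have no exceptional zero. The prime number theorem for Hecke $L$-functions (see \cite{lo} or \cite[Chapter 5]{ik}) then gives
$$\sum_{\ell\leq y}\psi(\mathrm{Frob}_\ell)\ll y\exp\bigl(-c'\sqrt{\log y}\bigr)\qquad(y\geq z_l)$$
with $c'>0$ depending only on $M$ and $N$. As $\log z_l\geq(\log X)^{c_1}$, this proves (c).
\end{proof}

\section{Distribution of the reduced matrix}\label{sec:final}

Proposition \ref{cover} supplies the randomness of the variables $\mu_{ijl}$ required by Lemma \ref{bias}. It remains to treat $Q$, $K$, and $K'$.

\begin{lemm}\label{uniform1}
Fix $M$ and $r_0$. Let $d$ belong to a good box, and let $\sigma$ be such that $r_1\leq r_0$. Choose a type uniformly subject to $\sum b_i=\sigma$. As $X\to\infty$, the matrix $\Sigma$ is asymptotically uniform among the matrices of size $r_1+m$ whose upper left $r_1\times r_1$ block is zero.
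\end{lemm}
\begin{proof}
The vectors $b_1,\dots,b_m$ are independent and uniform. The symmetric matrix $C'$ is uniform and independent of them, its diagonal being randomized by the $C_{iM}$. Consider a nonzero linear form in the three nontrivial blocks of (\ref{sigma}), and let $T$ be its matrix of coefficients on the lower right block.

If $T$ is not alternating, averaging over $C'$ shows that the form is unbiased. If $T=0$, the form is linear in $b_1,\dots,b_m$, and it is nonzero by Lemma \ref{nondeg}. Finally, suppose that $T$ is alternating with $T_{ij}=1$. The part of the form that is bilinear in $b_i$ and $b_j$ is $\ip{b_i,(\Theta+\Theta^T)b_j}$. Its rank tends to infinity by Lemma \ref{nondeg}, so the bias tends to zero by (\ref{box}).
\end{proof}

\begin{lemm}\label{uniform2}
Fix $r_0$ and $m_0$, and let $r_1,r\leq r_0$. Choose $\Sigma$ uniformly among the matrices of size $r_1+m$ that have upper left block zero, both off-diagonal blocks of rank $r_1$, and corank $r$. Choose a bordering uniformly. As $m\to\infty$, the entries $Q_{ij},K_{ib},K'_{aj}$ with $i,j\leq m_0$ become jointly uniform.
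\end{lemm}
\begin{proof}
Restrict $Q,K,K'$ to the $m$ variable indices. By the condition on the off-diagonal blocks, $K$ and $K'$ still have rank $r$. The rank of $Q$ is at least $m-2r_0$. The law of the bordered matrix is invariant under changes of basis in the variable rows and columns. So the law of $(Q,K,K')$ is invariant under
$$(Q,K,K')\longmapsto(g_1Qg_2,\ g_1K,\ K'g_2),\qquad g_1,g_2\in\GL_m(\F_2).$$

Fix $Q,K,K'$ and choose $g_1,g_2$ at random. The first $m_0$ rows $\xi_i$ of $g_1$ and the first $m_0$ columns $\xi'_j$ of $g_2$ are asymptotically independent and uniform. A nontrivial linear combination of the $\xi_iQ\xi_j'$ and the coordinates of the $\xi_iK$ and $K'\xi_j'$ either is a nonzero linear form, or has a bilinear part of rank at least $m-2r_0$. In both cases its bias tends to zero.
\end{proof}

We can now combine these results. Make the following random choices in order: a box, conditioned to be good; a uniform type; a uniform bordering of $\Sigma$; a uniform grid $\XX$ of this type in the box; and a uniform point $x\in\XX$. By Lemma \ref{goodbox} and Proposition \ref{cover}(a),(b), $D_x$ is asymptotically uniform among the $D\leq X$ for which $-D$ is a fundamental discriminant.

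\begin{theo}\label{grids}
For each $\delta>0$ there is $r_0$ with the following property. For every $k\geq 1$ there are $M$ and $N$ such that, for large $X$, the following holds with probability at least $1-\delta$: we have $r\leq r_0$, and the distribution of $(\omega,Z)$ modulo $2^k$ on $\XX$ is within $\delta$ of the uniform distribution on $(\Z/2^k\Z)^\times\times2M_r(\Z/2^k\Z)$.
\end{theo}
\begin{proof}
By \cite{fk}, the $4$-rank has a limiting probability distribution. The integer $r$ is the corank of $\overline R$, so $r\leq r_4(D_x)+O(1)$ by (\ref{corank}).

The integer $r_1$ depends only on $(d,\sigma)$. This pair has asymptotically the same law as $(d,b(\ell))$ for a uniform $\ell\in Y_M$, and for the latter pair (\ref{corank}) gives $r_1\leq r_4(d\ell)+O(1)$. Given $Y_1,\dots,Y_{M-1}$, the discriminant $-d\ell$ is asymptotically uniform among those of absolute value at most $X/(z_1\cdots z_{M-1})$. This follows from (\ref{turan}) for the $M$-th range alone. We may therefore choose $r_0$, \emph{independently of $M$}, so that $r,r_1\leq r_0$ with probability at least $1-\delta/4$ for large $X$.

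Let $\mathcal E$ be the event that $r,r_1\leq r_0$ and that both off-diagonal blocks of $\Sigma$ have rank $r_1$. By Lemma \ref{uniform1}, $\mathcal E$ has probability at least $1-\delta/2$ when $M$ and then $X$ are large.

Fix a value of $r\leq r_0$, and fix $(s,\alpha,\beta)$ as in Section \ref{sec:crit}. Take the expectation of Proposition \ref{criterion} over the part of $\mathcal E$ with this value of $r$. By Lemmas \ref{uniform1} and \ref{uniform2}, the relevant entries of $Q,K,K'$ may be replaced by uniform ones. The error in doing so is at most $\epsilon(M)+o(1)$, where $\epsilon(M)\to0$ as $M\to\infty$ with $m_0$ fixed. Given the box, the type, and the bordering, Proposition \ref{cover}(c) shows that the $\mu_{ijl}$ of each cube are asymptotically uniform. Lemma \ref{bias} now bounds the expectation of $|\phi(s,\alpha,\beta)|^{8^s}$ over this event by
$$(2s\cdot2^{-n})^{2^{-2s-1}}+2m_0/N+\epsilon(M)+o(1).$$
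This is as small as we like if we take first $n$, then $N$ and $M$, and then $X$ large. The number of choices of $(r,s,\alpha,\beta)$ that need to be considered is bounded in terms of $r_0$ and $k$. The result follows from Markov's inequality and Fourier inversion.
\end{proof}

Suppose that $(\omega,Z)$ is Haar-distributed on $\Z_2^\times\times2M_r(\Z_2)$. Then $\omega\det Z$ is almost surely nonzero, and its unit part is uniform in $\Z_2^\times$ and independent of its valuation. Given $\delta$, take $r_0$ as in Theorem \ref{grids}. Take any $j_0$ so large that, for each $r\leq r_0$, this valuation exceeds $j_0$ with probability less than $\delta$.

Now apply Theorem \ref{grids} with $k+j_0$ in place of $k$, and use (\ref{jacobi}). For large $X$, the pair
$$\bigl(\ord_2H(D),\ h_\odd(D)\bmod 2^k\bigr)$$
is within $O(\delta)$ in total variation of a pair whose second member is uniform in $(\Z/2^k\Z)^\times$ and independent of the first. Since $\delta$ is arbitrary, both assertions of Theorem \ref{maintheorem} follow.

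\end{document}
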